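\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Conformal dimension and the Mandelbrot set]{The boundary of the Mandelbrot set is minimal for conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

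\begin{document}

\begin{abstract}
We prove that every quasisymmetric image of the boundary of the Mandelbrot set, in any metric space, has Hausdorff dimension at least two. Thus the boundary has conformal dimension two, which strengthens Shishikura's theorem on its Hausdorff dimension. The same holds for every nonempty bifurcation locus of rational maps over the disc, and for the Julia set of a generic parameter in the boundary. The proof rests on a distortion estimate for Cantor sets resembling the inverted lattices which Fraser and Tyson showed to be extremal for the quasiconformal distortion of intermediate dimension. We obtain such Cantor sets from parabolic implosion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec:intro}

A lower bound for the dimension of a set is most useful in mapping theory when it survives deformation of the set. Shishikura \cite{Shi} proved that the boundary of the Mandelbrot set has Hausdorff dimension two. By the theorem of Gehring and V\"ais\"al\"a \cite{GV}, this property survives every quasiconformal map of the plane. We show that it also survives every quasisymmetric change of metric on the boundary itself. Such a deformation need not extend to the plane, so the Sobolev estimates behind \cite{GV} do not apply to it.

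\subsection{Conformal dimension}

An embedding $f:X\to Y$ of metric spaces is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
$$
d(x,a)\le t\,d(x,b)\quad\Longrightarrow\quad d(f(x),f(a))\le \eta(t)\,d(f(x),f(b))
$$
for all $x,a,b\in X$ and $t>0$. Pansu's \emph{conformal dimension} \cite{Pan} is
$$
C\dim_H X=\inf\{\dim_H f(X): f \text{ a quasisymmetric embedding of } X\}.
$$
The space $X$ is \emph{minimal} if $C\dim_H X=\dim_H X$. We refer to \cite{MT} for the general theory.

Hausdorff dimension alone gives little information about this infimum. Kovalev \cite{Kov} proved that $C\dim_HX=0$ whenever $\dim_HX<1$. Romney \cite{Rom} constructed a planar graph with Hausdorff dimension two and conformal dimension one, and Miller and Tian \cite{MiT} showed that the Brownian tree has the same pair of dimensions. Known minimal sets include products of compact Euclidean sets with an interval \cite{BT}, the graph of one-dimensional Brownian motion \cite{BHL}, and fat fractal percolation \cite{AEP}.

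\subsection{Parameter spaces and Julia sets}

For $d\ge2$ let $P_c(z)=z^d+c$, let $J_c$ be its Julia set, and let $\cM_d$ be the set of $c$ for which the orbit of $0$ is bounded. Thus $\cM_2$ is the Mandelbrot set.

The established results for connected polynomial Julia sets give the smallest possible value. Carrasco Piaggio \cite{Car} proved that these sets have conformal dimension one in the semihyperbolic case, and Kinneberg \cite{Kin} extended this to connected boundaries of planar John domains. We know of no earlier example of a connected polynomial Julia set with $C\dim_H>1$. For $\partial\cM_2$ we know of no earlier bounds beyond the trivial ones, $1\le C\dim_H\partial\cM_2\le2$. Our main theorem determines this value.

\begin{thm}\label{th:main}
Let $d\ge2$ and let $V\subset\C$ be an open set which meets $\partial\cM_d$. Then
$$
C\dim_H(V\cap\partial\cM_d)=2 .
$$
In particular, the boundary of the Mandelbrot set is minimal for conformal dimension.
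\end{thm}

The same construction applies in the dynamical plane.

\begin{thm}\label{th:julia}
For each $d\ge 2$, the parameters $c\in\partial\cM_d$ with $C\dim_HJ_c=2$ contain a dense $G_\delta$ subset of $\partial\cM_d$.
\end{thm}

McMullen's universality theorem \cite{McM2} carries Theorem \ref{th:main} to other families.

\begin{cor}\label{cor:bif}
The bifurcation locus of a holomorphic family of rational maps over the unit disc is either empty or has conformal dimension two.
\end{cor}

With $\dim_H$ in place of $C\dim_H$, these three statements are due to Shishikura \cite{Shi} and McMullen \cite{McM2}. Their results already imply that the conformal \emph{Assouad} dimension equals two, since a planar set of dimension two has the plane as a weak tangent. That argument says nothing about $C\dim_H$, as Romney's example shows. Our theorems give the value two for $C\dim_H$, and hence for all of the conformal intermediate and box-counting dimensions and conformal Assouad spectra considered in \cite{FT}.

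\subsection{Inverted lattices and windows of scales}

Our distortion estimate has a parallel in the work of Fraser and Tyson \cite{FT}. They study the distortion of a set through a window of scales $[\delta^{1/\theta},\delta]$, as measured by the intermediate dimension $\overline\dim_\theta$. Writing $\Phi(s)=1/s-1/2$, they show that a $K$-quasiconformal map of the plane changes $\Phi(\overline\dim_\theta E)$ by a factor of at most $K$. They also show that this bound is attained by the inverted lattices
$$
E_q=\{|x|^{-1-1/q}x: x\in\N^2\},\qquad \Phi(\overline\dim_\theta E_q)=\frac1{2q\theta};
$$
see \cite[Section 7.1]{FT}. At distance $\delta=N^{-1/q}$ from the origin, $E_q$ resembles an $N\times N$ grid of mesh $N^{-1-1/q}=\delta^{q+1}$. When $q$ is large, this grid occupies nearly all of the scales between its mesh and $1$. For a fixed $K$, the set therefore remains nearly two-dimensional under $K$-quasiconformal maps.

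We prove a version of this law for Hausdorff dimension and for maps defined only on the set. Our sets resemble one window of $E_q$ repeated at all scales. Below, $tU$ denotes the disc concentric with a disc $U$ and $t$ times as large.

\begin{defn}\label{def:lattice}
Let $q\ge1$ and $N\ge2$ be integers and let $A\ge1$. Put $\ell=N^{-1-1/q}$ and $I_N=\{1,\dots,N\}^2$. A \emph{$(q,N,A)$-lattice system} on an open disc $U$ of radius $r$ is a family of holomorphic maps $G_v:U\to\frac12U$, $v\in I_N$, such that
\begin{align}
A^{-1}\ell\,|z-z'|&\le|G_v(z)-G_v(z')|\le A\ell\,|z-z'|,\label{eq:L1}\\
A^{-1}r\ell\,|v-v'|&\le|G_v(z)-G_{v'}(z')|\le Ar\ell\,|v-v'|\qquad(v\ne v')\label{eq:L2}
\end{align}
for all $z,z'\in U$. Its \emph{limit set} is the nonempty compact set $\Lambda\subset U$ with $\Lambda=\bigcup_vG_v(\Lambda)$.
\end{defn}

For $H,k\ge1$, we call an embedding $f$ of a set $E\subset\C$ into a metric space \emph{$(H,k)$-controlled} if
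$$
|x-a|\le t|x-b|\quad\Longrightarrow\quad d(f(x),f(a))\le Ht^k\,d(f(x),f(b))
$$
for all $x,a,b\in E$ and $t\ge1$.

\begin{thm}\label{th:distortion}
Let $H,k,A\ge1$, let $q\in\N$, and suppose that $1\le s<2q/(q+k)$. There is $N_0=N_0(H,k,A,q,s)$ with the following property. If $\Lambda$ is the limit set of a $(q,N,A)$-lattice system with $N\ge N_0$, and $f$ is an $(H,k)$-controlled embedding of $\Lambda$, then $\cH^s(f(\Lambda))>0$.
\end{thm}

The threshold in this theorem is $\Phi(s)=k/(2q)$. This is the value given by the Fraser--Tyson bound for the box-counting dimension of an image of $E_q$, with $k$ in the role of $K$.

Each set $\Lambda$ is uniformly disconnected and has conformal dimension zero. So the order of the choices in the proof of Theorem \ref{th:main} is essential. We first fix a quasisymmetric map of $\partial\cM_d$, and then choose $q$ and $N$. We must then find a copy of $\Lambda$ in $\partial\cM_d$ whose distortion is bounded independently of $q$ and $N$.

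Several ingredients have a history. Passing from hyperbolic sets to the parameter plane is Shishikura's strategy \cite{Shi}. That the implosion of a parabolic point with $q$ petals creates a rank two structure, and Julia sets of dimension near $2q/(q+1)$, is due to McMullen \cite{McM1}; see also \cite{Zin,HS}. We construct this structure from the beginning, because we need the full geometry in Definition \ref{def:lattice}, and we need it at parameters in $\partial\cM_d$. The proof of Theorem \ref{th:distortion} is a discrete length--area argument in the tradition of \cite{Pan}. Its closest antecedent is the result of Anttila, Eriksson-Bique and Py\"or\"al\"a \cite{AEP} that power quasisymmetries cannot lower the dimension of dense fractal percolation.

\subsection{Outline of the paper}

Section \ref{sec:background} collects background material, including a proof of the form of Lavaurs' theorem which we use. Section \ref{sec:distortion} proves Theorem \ref{th:distortion}. In Section \ref{sec:implosion} we construct lattice systems of inverse branches of $P_c$, and in Section \ref{sec:transfer} we embed their limit sets in $\partial\cM_d$. Section \ref{sec:proofs} proves Theorems \ref{th:main} and \ref{th:julia} and Corollary \ref{cor:bif}. Section \ref{sec:questions} lists some open questions.

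\section{Background and notation}\label{sec:background}

We write $D(z,r)$ for an open disc and $\bH$ for the open upper half-plane. A \emph{high half-plane} is a set $\{\Im\zeta>R\}$ with $R$ sufficiently large. The notation $a\asymp b$ means that $a/b$ lies between two positive constants. Superscripts on maps denote iteration.

\subsection{Controlled embeddings}\label{subsec:controlled}

If $h$ is $(H_1,k_1)$-controlled with values in $\C$ and $f$ is $(H,k)$-controlled on the image of $h$, then $f\circ h$ is $(HH_1^k,kk_1)$-controlled. There is an absolute constant $H_0\ge1$ for which the following two standard facts hold.
\begin{itemize}
\item[(C1)] A univalent map on a disc $U$ is $(H_0,1)$-controlled on the closure of $\frac12U$. This is Koebe's distortion theorem.
\item[(C2)] If $\iota_c:E\to\C$, $c\in D(c_1,\rho)$, is a holomorphic motion with $\iota_{c_1}=\id$, then $\iota_c$ is $(H_0,2)$-controlled for $|c-c_1|\le\rho/3$. Indeed, $\iota_c$ extends to a $2$-quasiconformal map of $\C$; see \cite{Slo} and \cite[Chapters 3 and 12]{AIM}.
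\end{itemize}
The next lemma is a local form of a familiar property of connected spaces \cite[Chapter 11]{Hei}.

\begin{lem}\label{lem:power}
Let $X\subset\C$ be connected and let $f$ be a quasisymmetric embedding of $X\cap D(x_0,3r)$. Then $f$ is $(H,k)$-controlled on $X\cap D(x_0,r)$ for some $H,k\ge1$.
\end{lem}

\begin{proof}
Put $H=\max\{\eta(2),2\}$ and $k=\log_2H$. Let $x,a,b\in X\cap D(x_0,r)$ satisfy $|x-a|\le t|x-b|$, where $t\ge1$ and $b\neq x$. Let $j\ge0$ be least with $|x-a|\le2^{j+1}|x-b|$, so that $2^j\le t$. By connectedness there are points $b_1,\dots,b_j\in X$ with $|x-b_i|=2^i|x-b|<|x-a|$, and these lie in $D(x_0,3r)$. Applying quasisymmetry $j+1$ times gives
$$
d(f(x),f(a))\le H^{j+1}d(f(x),f(b))\le Ht^kd(f(x),f(b)).\qedhere
$$
\end{proof}

\subsection{Unicritical polynomials}\label{subsec:poly}

We use the following classical facts \cite{DH,CG,Mil}. The set $\partial\cM_d$ is connected, and $J_c$ is connected for $c\in\cM_d$. For $c\notin\cM_d$ all cycles of $P_c$ are repelling. The functions $c\mapsto P_c^n(0)$ do not form a normal family near any point of $\partial\cM_d$. Every point of $\partial\cM_d$ is a limit of parameters for which $0$ is periodic. Finally, if the orbit of $0$ under $P_c$ lands on a repelling cycle, then $c\in\partial\cM_d$.

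\begin{lem}\label{lem:parabolic}
Let $V$ be a disc which meets $\partial\cM_d$, and let $q_0\ge2$. There is $c_0\in V$ such that $P_{c_0}$ has a periodic point $\alpha$ whose multiplier is a primitive $q$th root of unity with $q\ge q_0$. Moreover, the multiplier $\lambda(c)$ of its continuation $\alpha(c)$ satisfies $\lambda'(c_0)\ne0$.
\end{lem}

\begin{proof}
The disc $V$ contains a parameter for which $0$ is periodic, say with period $m$, and also a parameter outside $\cM_d$. Join them by a path in $V$ avoiding the finitely many $c$ for which $P_c^m(z)-z$ has a multiple root. Continue the critical cycle analytically along this path. Its multiplier starts at $0$ and ends outside the closed unit disc. So the multiplier is a nonconstant holomorphic function which somewhere has modulus one. Near that point it takes all values in an arc of the unit circle, and its critical points are isolated. The arc contains infinitely many roots of unity.
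\end{proof}

\subsection{Fatou coordinates}\label{subsec:fatou}

Fix $c_0$, $\alpha$ and $q$ as in Lemma \ref{lem:parabolic}, and let $m$ be the exact period of $\alpha$. Put
$$
F_c=P_c^{mq},\qquad F=F_{c_0},\qquad J=J_{c_0}.
$$
Every cycle of attracting petals attracts a critical point, so there is just one such cycle. Hence $\alpha$ has exactly $q$ attracting directions. The $mq$ Fatou components which contain petals are permuted cyclically by $P_{c_0}$, and one of them, $\Omega$, contains $0$. We choose $\alpha$ within its cycle so that the $F$-orbits in $\Omega$ converge to $\alpha$. The map $F:\Omega\to\Omega$ is proper and has $0$ as its only critical point.

Remove the non-resonant terms of $P_c^m$ at $\alpha(c)$ up to degree $3q$. This gives a local coordinate $x$, depending holomorphically on $c$, in which
$$
F_c(x)=\lambda(c)^qx\bigl(1+a_1(c)x^q+a_2(c)x^{2q}+O(x^{3q})\bigr),\qquad a_1(c_0)\ne0 .
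$$
Set $\mu=\lambda(c)^{-q^2}$. This is a local coordinate for $c$ near $c_0$, and it equals $1$ at $c_0$. In the variable $w=-1/(q\mu a_1x^q)$ the map $F_c$ becomes
\begin{equation}\label{eq:normal}
w\mapsto\mu w+1+\frac{B}{w}+O(|w|^{-2}),\qquad |w|\to\infty,
\end{equation}
uniformly for $c$ near $c_0$, where $B=B(c)$ is holomorphic. We regard $w$ as a point on the Riemann surface of the logarithm, with $\arg w=0$ corresponding to the attracting direction in $\Omega$. Write $B_0=B(c_0)$.

For $c=c_0$, one iterate increases $w-B_0\log w$ by $1+O(|w|^{-2})$. Summing these errors along forward and backward orbits gives the usual Fatou coordinates \cite{Mil,Shi,Shi2}. They have the following properties, for each $\eps>0$.
\begin{itemize}
\item[(P1)] There is a holomorphic map $\varphi:\Omega\to\C$ with $\varphi\circ F=\varphi+1$ and $\varphi(0)=0$. The points with $|w|$ large and $|\arg w|\le\pi-\eps$ lie in $\Omega$. On this sector $\varphi$ is univalent, and $\varphi=w-B_0\log w+C_1+o(1)$ as $|w|\to\infty$.
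\item[(P2)] There is a nonconstant entire function $\psi$ with $\psi(\zeta+1)=F(\psi(\zeta))$. It has a univalent inverse branch $\psi^{-1}$ on the sector where $|w|$ is large and $|\arg w-\pi|\le\pi-\eps$, and there $\psi^{-1}=w-B_0\log w+C_2+o(1)$.
\end{itemize}
The images of these sectors contain the distant parts of slightly narrower sectors. In particular, there is $C_3\neq0$ such that
\begin{equation}\label{eq:psi-asymp}
\psi(\zeta)-\alpha=(C_3+o(1))\,\zeta^{-1/q}\qquad\text{as }|\zeta|\to\infty,\quad\eps\le\arg\zeta\le2\pi-\eps .
\end{equation}
We are free to precompose $\psi$ with a translation.

\subsection{Lavaurs maps}

The following statement is a version of Lavaurs' theorem \cite{Lav}; see also \cite{Dou,Shi,Shi2}. It is usually stated for one petal, so we include a proof. The method is the standard one of approximate Fatou coordinates, as in \cite{BSU}.

\begin{prop}\label{prop:lavaurs}
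There are holomorphic functions $c_n:D(0,1)\to\C$, defined for large $n$ and converging uniformly to $c_0$, such that
$$
F_{c_n(\sigma)}^{\,n}(z)\longrightarrow\psi(\varphi(z)+\sigma)
$$
locally uniformly for $(\sigma,z)\in D(0,1)\times\Omega$.
\end{prop}

\begin{proof}
Put $\nu=n-\sigma+C_2-C_1-2\pi iB_0$, and define $c=c_n(\sigma)$ by $\mu=e^{2\pi i/\nu}$. Write $\mu^t=e^{2\pi it/\nu}$ and introduce a variable $t$ by
$$
w=w(t)=\frac{\mu^t-1}{\mu-1}=\frac{\sin(\pi t/\nu)}{\sin(\pi/\nu)}\,e^{i\pi(t-1)/\nu}.
$$
Then $w(t+1)=\mu w(t)+1$. Restrict $z$ to a compact subset of $\Omega$. Let $R$ be a large integer and let $n$ be large in terms of $R$. All implied constants below are independent of $R$ and $n$.

For $R\le j\le n-R$ put $\delta_j=\min\{j,n-j\}$. On the disc $|t-j|\le\delta_j^{1/2}$ we have
$$
|\mu^t|\asymp1,\qquad|w|\asymp\delta_j,\qquad\arg w=\pi j/n+O(R^{-1/2}),
$$
which fixes a branch of $\log w$ on the union of these discs. Also $w'(t)=\mu^t(1+O(1/n))$ and $w''(t)=O(1/n)$. Hence \eqref{eq:normal} takes the form
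$$
t\mapsto t^*=t+1+\frac{B}{\mu^tw}+O(\delta_j^{-2}).
$$
Define
$$
L(t)=\log w-\frac{2\pi it}{\nu}+\mu^{-t},\qquad\Xi(t)=t-BL(t).
$$
Direct differentiation gives $L'(t)=\frac{\log\mu}{\mu-1}\cdot\frac1{\mu^tw}$. Thus $L'=(\mu^tw)^{-1}+O(\delta_j^{-2})$ and $L''=O(\delta_j^{-2})$, whilst $L=O(\log\delta_j)$. It follows that, for $|t-j|\le\frac12\delta_j^{1/2}$,
\begin{equation}\label{eq:step}
\Xi(t^*)=\Xi(t)+1+O(\delta_j^{-2}).
\end{equation}

Let $o(1)$ denote a quantity which tends uniformly to zero when first $n\to\infty$ and then $R\to\infty$. For fixed $R$ we have $F_c^R(z)\to F^R(z)$, and $w(t)\to t$ on bounded sets. By (P1), the point $F_c^R(z)$ therefore has a coordinate $t_R=R+O(\log R)$, and
$$
\Xi(t_R)=\varphi(z)+R-C_1-B_0+o(1).
$$
Put $t_{j+1}=t_j^*$. We claim that $|t_j-j|\le\frac12\delta_j^{1/2}$ for $R\le j\le n-R$. Suppose that this holds up to some $j<n-R$. Then $t_{j+1}$ lies within $\delta_{j+1}^{1/2}$ of $j+1$, and summing \eqref{eq:step} gives
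\begin{equation}\label{eq:sum}
\Xi(t_{j+1})=\Xi(t_R)+(j+1-R)+O(1/R).
\end{equation}
Since $\Xi(t_R)=R+O(1)$, we get $t_{j+1}=j+1+O(\log\delta_{j+1})$. This proves the claim for large $R$.

The point $z'=F_c^{n-R}(z)$ thus has $t_{n-R}-\nu=-R+O(\log R)$, and its coordinate $w$ has argument near $\pi$. Since $w(\nu+t)=w(t)$, we obtain from (P2) that
\begin{align*}
\Xi(t_{n-R})-\nu&=w-B_0(\log w-2\pi i+1)+o(1)\\
&=\psi^{-1}(z')-C_2+2\pi iB_0-B_0+o(1).
\end{align*}
Together with \eqref{eq:sum} and the definition of $\nu$, this yields $\psi^{-1}(z')=\varphi(z)+\sigma-R+o(1)$. For fixed $R$ the maps $F_c^R$ converge locally uniformly to $F^R$. Hence
$$
F_c^n(z)=F^R(z')+o(1)=\psi(\varphi(z)+\sigma)+o(1).\qedhere
$$
\end{proof}

\section{Distortion of lattice systems}\label{sec:distortion}

Fix a $(q,N,A)$-lattice system with limit set $\Lambda$. For a word $\bi=v_1\cdots v_n$ in the alphabet $I_N$, put $G_\bi=G_{v_1}\circ\cdots\circ G_{v_n}$ and $\Lambda_\bi=G_\bi(\Lambda)$. The maps $G_v$ are univalent, have disjoint images, and contract the hyperbolic metric of $U$ uniformly. So $\Lambda$ is a Cantor set coded by infinite words, and it lies in $\frac12U$. From \eqref{eq:L1} and \eqref{eq:L2},
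\begin{equation}\label{eq:diams}
\frac{r\ell N}{2A}\le\diam\Lambda\le2Ar\ell N,\qquad
\diam\Lambda_v\ge\frac{\ell}{A}\diam\Lambda\ge\frac{r\ell N^{-1/q}}{2A^2}.
\end{equation}

\subsection{An estimate across one window}

\begin{lem}\label{lem:window}
There is $C=C(H,k,A)$ such that, for every $(H,k)$-controlled embedding $f$ of $\Lambda$ and every $s\ge1$,
$$
\Bigl(\sum_{v\in I_N}(\diam f(\Lambda_v))^s\Bigr)^{1/s}\ge C^{-1}N^{2/s-1-k/q}\diam f(\Lambda).
$$
\end{lem}

\begin{proof}
Write $D=\diam f(\Lambda)$ and $D_v=\diam f(\Lambda_v)$, and choose points $x_v\in\Lambda_v$. By \eqref{eq:diams} there is $y_v\in\Lambda_v$ with $|x_v-y_v|\ge r\ell N^{-1/q}/(4A^2)$. If $|v-v'|=1$, then $|x_v-x_{v'}|\le Ar\ell\le4A^3N^{1/q}|x_v-y_v|$. Therefore
\begin{equation}\label{eq:neighbour}
d(f(x_v),f(x_{v'}))\le H(4A^3)^kN^{k/q}D_v .
\end{equation}

Fix a row of $I_N$, and let $x=x_{(1,j)}$ and $x'=x_{(N,j)}$ be the points at its ends. Then $|x-x'|\ge r\ell N/(2A)$, so $|x-y|\le4A^2|x-x'|$ for all $y\in\Lambda$. Hence $D\le2H(4A^2)^kd(f(x),f(x'))$. The triangle inequality along the row and \eqref{eq:neighbour} now give
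$$
D\le CN^{k/q}\sum_{i=1}^ND_{(i,j)} .
$$
Sum over the $N$ rows and apply H\"older's inequality to obtain
$$
ND\le CN^{k/q}\sum_vD_v\le CN^{k/q}N^{2(1-1/s)}\Bigl(\sum_vD_v^s\Bigr)^{1/s}.\qedhere
$$
\end{proof}

\subsection{Proof of Theorem \ref{th:distortion}}

By (C1), all of the maps $f\circ G_\bi$ are $(HH_0^k,k)$-controlled on $\Lambda$. The hypothesis on $s$ says that $2/s-1-k/q>0$. Write $D_\bi=\diam f(\Lambda_\bi)$. Lemma \ref{lem:window} provides $N_0=N_0(H,k,A,q,s)$ such that, for $N\ge N_0$,
\begin{equation}\label{eq:super}
\sum_{v\in I_N}D_{\bi v}^s\ge D_\bi^s\qquad\text{for every word }\bi .
\end{equation}
Define a probability measure $\omega$ on $\Lambda$ by
$$
\omega(\Lambda_{\bi v})=\omega(\Lambda_\bi)\,\frac{D_{\bi v}^s}{\sum_{v'}D_{\bi v'}^s}.
$$
By \eqref{eq:super} and induction, $\omega(\Lambda_\bi)\le(D_\bi/D)^s$, where $D=\diam f(\Lambda)$. In particular, $\omega$ has no atoms.

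Let $E\subset\Lambda$ be a Borel set with at least two points, and let $\bi$ be the longest word with $E\subset\Lambda_\bi$. Then $E$ contains points $G_\bi(x)$ and $G_\bi(x')$, where $x$ and $x'$ lie in different sets $\Lambda_v$. By \eqref{eq:L2} and \eqref{eq:diams}, every $y\in\Lambda$ satisfies $|x-y|\le2A^2N|x-x'|$. Since $f\circ G_\bi$ is controlled, $D_\bi\le C'\diam f(E)$, where $C'$ does not depend on $E$. Thus
$$
\omega(E)\le(C'/D)^s(\diam f(E))^s .
$$
The mass distribution principle gives $\cH^s(f(\Lambda))>0$. \qed

\section{Lattice systems from parabolic implosion}\label{sec:implosion}

This section is devoted to the following proposition. It is important that $A$ does not depend on $N$.

\begin{prop}\label{prop:systems}
Let $V$ be a disc which meets $\partial\cM_d$, and let $q_0\ge2$. There are $q\ge q_0$, $A\ge1$ and a disc $U$ with the following property. For every sufficiently large $N$ there are a disc $W\subset V$ centred on $\partial\cM_d$, integers $n_v\ge1$, and $(q,N,A)$-lattice systems $(G_{v,c})_{v\in I_N}$ on $U$, one for each $c\in W$, such that $G_{v,c}(z)$ is holomorphic in $(c,z)$ and
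$$
P_c^{n_v}\circ G_{v,c}=\id .
$$
\end{prop}

We choose $c_0\in V$ by Lemma \ref{lem:parabolic} and use the notation of Section \ref{subsec:fatou}. One direction of the lattice will come from $F$. The other will come from the Lavaurs map $\psi\circ\varphi$, after a suitable translation of the variable of $\psi$.

\subsection{Choice of the Lavaurs map}

We arrange that the Lavaurs map sends the critical point to a lowest point of the Julia set, as seen in the repelling Fatou coordinate. This choice makes the upper end of the Fatou cylinder repelling, and it lets us approximate the Lavaurs map from within $\partial\cM_d$.

\begin{lem}\label{lem:S}
After precomposing $\psi$ with a translation, we have $\psi(0)\in J$ and $\psi(\bH)\cap J\ne\emptyset$, and there is a univalent map $S:\bH\to\bH$ such that
\begin{itemize}
\item[(i)] $\psi(S(\bH))\subset\Omega$ and $\varphi\circ\psi\circ S=\id$;
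\item[(ii)] $S(\zeta+1)=S(\zeta)+1$, and $S(\zeta)=\zeta+\tau+O(e^{-2\pi\Im\zeta})$ as $\Im\zeta\to+\infty$, where $\Im\tau>0$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1: the normalisation.} The set $Y=\psi^{-1}(J)$ is closed and invariant under integer translations. Suppose that $|\Re\zeta|\le1$. As $\Im\zeta\to+\infty$, the point $\psi(\zeta)$ has $\arg w\to\pi/2$, so it lies in $\Omega$. As $\Im\zeta\to-\infty$, it has $\arg w\to3\pi/2$, so it lies in the Fatou component $\Omega'$ of the attracting direction $\arg w=2\pi$. Since $q\ge2$, we have $\Omega'\ne\Omega$. It follows that $Y$ is nonempty and lies in a horizontal strip. Translate so that $0\in Y\subset\overline\bH$.

Now $\psi$ maps the open lower half-plane into $\Omega'$, and it maps a high half-plane into $\Omega$. In particular, the open set $\psi^{-1}(\Omega)$ lies in $\bH$. By Liouville's theorem, $\psi$ takes some value in the basin of infinity. It does so on an open set, which must also lie in $\bH$. A vertical ray going upwards from this set crosses $Y$. Hence $Y\cap\bH\ne\emptyset$.

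On a high half-plane, $\varphi(\psi(\zeta))-\zeta$ is $1$-periodic, and by (P1) and (P2) it has a limit as $\Im\zeta\to+\infty$. So $\varphi\circ\psi$ has an inverse branch $S$ on a high half-plane, which commutes with integer translations and has the expansion in (ii) for some $\tau\in\C$. We must extend $S$ to $\bH$ and show that $\Im\tau>0$.

\smallskip
\emph{Step 2: inverting $\varphi$.} By (P1), $\varphi$ has an inverse branch $\chi$ on the distant part of the sector $0<\arg\zeta<3\pi/4$. This region contains a quadrant $\bH\cap\{\Re\zeta>R\}$, on which $\chi(\zeta+1)=F(\chi(\zeta))$. The proper map $F^n:\Omega\to\Omega$ has critical values $F^i(0)$, $1\le i\le n$, and $\varphi$ is real at these points. So $\zeta\mapsto\chi(\zeta+n)$ avoids them, and it lifts under $F^n$ on the simply connected set $\bH\cap\{\Re\zeta>R-n\}$. Choosing the lifts which agree with $\chi$, we extend $\chi$ to a holomorphic map $\bH\to\Omega$. By the identity theorem,
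$$
\varphi\circ\chi=\id\quad\text{and}\quad\chi(\zeta+1)=F(\chi(\zeta))\quad\text{on }\bH,
$$
and $\chi=\psi\circ S$ on a high half-plane.

\smallskip
\emph{Step 3: extending $S$.} For $\zeta$ in a high half-plane, $\chi(\zeta-n)=\psi(S(\zeta)-n)\to\alpha$ as $n\to\infty$. Since $\Omega$ is bounded, Vitali's theorem shows that $\chi(\zeta-n)\to\alpha$ locally uniformly on $\bH$. Let $\Delta$ be a disc which is compactly contained in $\bH$ and meets the high half-plane. By \eqref{eq:normal}, the coordinates $w_n$ of the backward orbit $\chi(\zeta-n)$ satisfy $w_n/n\to-1$, uniformly for $\zeta\in\Delta$. For large $n$, the connected set $\chi(\Delta-n)$ therefore lies in a narrow sector about a single repelling direction. This direction is $\arg w=\pi$, as one sees from the high part of $\Delta$. Thus
$$
S(\zeta)=\psi^{-1}(\chi(\zeta-n))+n\qquad(n\text{ large})
$$
extends $S$ holomorphically to $\bH$, with $\psi\circ S=\chi$. This gives (i), and hence $S$ is univalent. Also $S(\bH)\subset\psi^{-1}(\Omega)\subset\bH$.

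\smallskip
\emph{Step 4: the sign of $\Im\tau$.} In the variable $e^{2\pi i\zeta}$, the map $S$ becomes a holomorphic self-map of the unit disc which fixes $0$ and has derivative $e^{2\pi i\tau}$ there. It is not onto, because $S$ omits the nonempty periodic set $Y\cap\bH$. The Schwarz lemma gives $\Im\tau>0$.
\end{proof}

From now on $\psi$ is normalised as in Lemma \ref{lem:S}, and we put $g=\psi\circ\varphi:\Omega\to\C$. By (i),
\begin{equation}\label{eq:gS}
g\circ\psi\circ S=\psi\qquad\text{on }\bH .
\end{equation}

\begin{lem}\label{lem:approx}
There are parameters $\hat c_i\in\partial\cM_d$ tending to $c_0$, and positive integers $k_i$, such that $F_{\hat c_i}^{k_i}\to g$ locally uniformly on $\Omega$.
\end{lem}

\begin{proof}
Let $0<\eps<1$. Since $\psi$ is open and $\psi(0)\in J$, the set $\psi(D(0,\eps))$ contains a repelling periodic point $p$ of $P_{c_0}$. Let $p(c)$ be its holomorphic continuation. By Proposition \ref{prop:lavaurs} and the normalisation $\varphi(0)=0$,
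$$
F_{c_n(\sigma)}^n(0)-p(c_n(\sigma))\longrightarrow\psi(\sigma)-p .
$$
By Hurwitz's theorem, for all large $n$ the left side vanishes at some $\sigma\in D(0,\eps)$. For this $\sigma$ the critical orbit lands on a repelling cycle, so $c_n(\sigma)\in\partial\cM_d$. Now let $\eps\to0$, take $n$ correspondingly large, and apply Proposition \ref{prop:lavaurs} again.
\end{proof}

\subsection{A lattice of inverse branches}

By Lemma \ref{lem:S} and the Schwarz lemma, $\Im S^b(\zeta)$ grows linearly in $b$, locally uniformly on $\bH$. Hence the Koenigs limit
$$
K(\zeta)=\lim_{b\to\infty}\bigl(S^b(\zeta)-b\tau\bigr)
$$
exists locally uniformly on $\bH$. It satisfies $K(\zeta+1)=K(\zeta)+1$ and $K\circ S=K+\tau$, and it is univalent, being a nonconstant limit of univalent maps. Moreover, $K(\zeta)=\zeta+o(1)$ as $\Im\zeta\to+\infty$. Thus $Z=\psi\circ K^{-1}$ is defined on a high half-plane, and \eqref{eq:psi-asymp} shows that
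\begin{equation}\label{eq:Z}
N^{1/q}\bigl(Z(N\zeta)-\alpha\bigr)\longrightarrow C_3\,\zeta^{-1/q}\qquad(N\to\infty)
\end{equation}
locally uniformly on $\bH$.

The iterated preimages of $\alpha$ are dense in the perfect set $J$, and the open set $\psi(\bH)$ meets $J$. We can therefore find $\zeta_*\in\bH$ and $j\ge0$ such that $P_{c_0}^j(\psi(\zeta_*))=\alpha$ and $\psi'(\zeta_*)\ne0$. As $0\notin J$, the map $P_{c_0}^j\circ\psi$ is locally univalent at $\zeta_*$. So there are a disc $U=D(\alpha,r)$ and a univalent map $\beta:5U\to\bH$ with
\begin{equation}\label{eq:beta}
P_{c_0}^j\circ\psi\circ\beta=\id .
\end{equation}
Put $\gamma=K\circ\beta$. We take $r$ so small that $\diam\gamma(4U)$ is less than half the length of the shortest nonzero vector of the lattice $\Z+\tau\Z$. None of these choices involves $N$.

For $v=(v_1,v_2)\in I_N$, put $a=N+v_1$, $b=N+v_2$ and $e_v=-a+b\tau$. For large $N$ define
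$$
G_v(z)=\psi\bigl(S^b(\beta(z))-a\bigr)=Z\bigl(\gamma(z)+e_v\bigr),\qquad z\in4U .
$$
The functional equation for $\psi$, together with \eqref{eq:gS} and \eqref{eq:beta}, gives
\begin{equation}\label{eq:inverse}
P_{c_0}^j\circ g^b\circ F^a\circ G_v=\id\qquad\text{on }4U .
\end{equation}
Each of the $b$ applications of $g$ here is made at a point of $\psi(S(\bH))\subset\Omega$.

For large $N$, the points $(\gamma(z)+e_v)/N$ lie in a fixed compact set $\Pi\subset\bH$. The limit in \eqref{eq:Z} is univalent on $\bH$. Since difference quotients also converge, the maps on the left of \eqref{eq:Z} are uniformly bounded and uniformly bi-Lipschitz on $\Pi$ for large $N$. Consequently $|G_v(z)-\alpha|=O(N^{-1/q})$, and
$$
|G_v(z)-G_{v'}(z')|\asymp N^{-1-1/q}\,\bigl|\gamma(z)-\gamma(z')+e_v-e_{v'}\bigr|
$$
for $z,z'\in4U$ and $v,v'\in I_N$, with constants independent of $N$. If $v=v'$, the last factor is comparable to $|z-z'|$, because $\gamma$ is univalent on $5U$. If $v\ne v'$, it is comparable to $|e_v-e_{v'}|\asymp|v-v'|$, by the choice of $r$.

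We conclude that there is $A_0\ge1$ such that, for all large $N$, the maps $G_v$ form a $(q,N,A_0)$-lattice system on $U$, with $G_v(4U)\subset\frac14U$.

\subsection{Proof of Proposition \ref{prop:systems}}

Fix such an $N$, and let $\hat c_i$ and $k_i$ be as in Lemma \ref{lem:approx}. Put $n_v=j+mq(a+bk_i)$ and
$$
T_{v,c}=P_c^{n_v}\circ G_v .
$$
By \eqref{eq:inverse} and Lemma \ref{lem:approx}, $T_{v,\hat c_i}\to\id$ uniformly on $3U$ as $i\to\infty$, for each of the finitely many $v$. Given $\eps>0$, we may thus choose $i$, and then a disc $W\subset V$ centred at $\hat c_i$, so that $|T_{v,c}-\id|<\eps$ on $3U$ for all $v\in I_N$ and $c\in W$.

If $\eps$ is small, then $T_{v,c}$ has an inverse branch on $2U$ which is within $\eps$ of the identity and is holomorphic in $c$. Set $G_{v,c}=G_v\circ T_{v,c}^{-1}$. Then $P_c^{n_v}\circ G_{v,c}=\id$. As $\eps\to0$, the maps $G_{v,c}$ converge to $G_v$ uniformly on $2U$, so their difference quotients converge uniformly on $U\times U$. For small $\eps$ they therefore form a $(q,N,2A_0)$-lattice system on $U$. Take $A=2A_0$. \qed

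\section{Transfer to the parameter plane}\label{sec:transfer}

Let $W=D(c_1,\rho)$ and $(G_{v,c})$ be as in Proposition \ref{prop:systems}, so that $c_1\in\partial\cM_d$. Let $\Lambda^c$ be the limit set for the parameter $c$, and put $\Lambda=\Lambda^{c_1}$. The fixed point of each nontrivial composition $G_{\bi,c}$ is a repelling periodic point of $P_c$. These points are dense in $\Lambda^c$, so
\begin{equation}\label{eq:inJ}
\Lambda^c\subset J_c .
\end{equation}
Matching points with the same coding defines bijections $\iota_c:\Lambda\to\Lambda^c$. They form a holomorphic motion over $W$, jointly continuous in $(c,z)$.

The next proposition is a quasisymmetric form of the transfer argument in \cite{Shi}.

\begin{prop}\label{prop:transfer}
There is an $(H_1,2)$-controlled embedding $h:\Lambda\to W\cap\partial\cM_d$, where $H_1$ is an absolute constant.
\end{prop}

\begin{proof}
The functions $c\mapsto P_c^n(0)$ are not normal on $D(c_1,\rho/4)$. By Montel's theorem they cannot all avoid the graphs of $c\mapsto\iota_c(z)$ for two distinct points $z\in\Lambda$. So there are $n$, $z_0\in\Lambda$ and $c_2\in D(c_1,\rho/4)$ such that $u_{z_0}(c_2)=0$, where
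$$
u_z(c)=P_c^n(0)-\iota_c(z).
$$
The function $u_{z_0}$ is not identically zero, since otherwise \eqref{eq:inJ} would give $W\subset\cM_d$.

We first arrange that this zero is simple, following the idea of \cite[Lemma 6.4]{BLS}. Suppose that it has order $p$. Then $|u_{z_0}'|\ge C^{-1}|u_{z_0}|^{1-1/p}$ near $c_2$. For $z\in\Lambda\setminus\{z_0\}$, the function $\delta_z(c)=\iota_c(z)-\iota_c(z_0)$ has no zeros, and $\log(2r/|\delta_z|)$ is positive and harmonic on $W$. Harnack's inequality gives
$$
|\delta_z'|\le C|\delta_z|\log(2r/|\delta_z|)\qquad\text{on }D(c_1,\rho/3),
$$
with $C$ independent of $z$. Let $z\to z_0$. Then $\delta_z\to0$ locally uniformly, so $u_z=u_{z_0}-\delta_z$ has a zero tending to $c_2$. At this zero $u_{z_0}=\delta_z$, and so
$$
|u_z'|\ge C^{-1}|\delta_z|^{1-1/p}-C|\delta_z|\log(2r/|\delta_z|)>0
$$
once $z$ is close to $z_0$. After changing $z_0$ and $c_2$, we may assume that $\kappa=u_{z_0}'(c_2)\ne0$.

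By continuity and Hurwitz's theorem, there are a disc $W'\subset D(c_1,\rho/3)$ about $c_2$ and a cylinder $\Lambda_\bi\ni z_0$ with the following property. For every $z\in\Lambda_\bi$ we have $|u_z'-\kappa|\le|\kappa|/2$ on $W'$, and $u_z$ has a zero $h_0(z)\in W'$. The derivative bound makes this zero unique.

Let $z,z'\in\Lambda_\bi$ and put $c=h_0(z)$. Then
$$
u_{z'}(h_0(z))-u_{z'}(h_0(z'))=u_{z'}(c)=\iota_c(z)-\iota_c(z').
$$
Hence
$$
\tfrac12|\kappa|\,|h_0(z)-h_0(z')|\le|\iota_c(z)-\iota_c(z')|\le\tfrac32|\kappa|\,|h_0(z)-h_0(z')| .
$$
This shows that $h_0$ is continuous and injective. The parameter $c$ depends only on $z$, so we may compare two such estimates with the same base point $z$. By (C2), $h_0$ is $(3H_0,2)$-controlled.

If $z=G_{\bi,c_1}(y)$, where $y\in\Lambda$ has a periodic coding, then the critical orbit for the parameter $h_0(z)$ lands on a repelling cycle. Thus $h_0(z)\in\partial\cM_d$. Such points $z$ are dense in $\Lambda_\bi$, so $h_0(\Lambda_\bi)\subset\partial\cM_d$. By (C1), the map $h=h_0\circ G_{\bi,c_1}$ is as required, with $H_1=3H_0^3$.
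\end{proof}

\section{Applications to conformal dimension}\label{sec:proofs}

In each case the upper bound holds because the set is planar. We prove the lower bounds.

\subsection{Proof of Theorem \ref{th:main}}

Let $f$ be a quasisymmetric embedding of $V\cap\partial\cM_d$, and let $1\le s<2$. By Lemma \ref{lem:power}, there is a disc $V'\subset V$ meeting $\partial\cM_d$ such that $f$ is $(H,k)$-controlled on $V'\cap\partial\cM_d$, for some $H$ and $k$. Choose $q_0\ge2$ with $s<2q_0/(q_0+2k)$.

Apply Proposition \ref{prop:systems} to $V'$ and $q_0$ to obtain $q$ and $A$. Next choose $N$ large enough for that proposition, and with
$$
N\ge N_0(HH_1^k,2k,A,q,s).
$$
Proposition \ref{prop:transfer} gives the limit set $\Lambda$ of a $(q,N,A)$-lattice system and an $(H_1,2)$-controlled embedding $h:\Lambda\to V'\cap\partial\cM_d$. The composition $f\circ h$ is $(HH_1^k,2k)$-controlled. By Theorem \ref{th:distortion},
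$$
\dim_Hf(V\cap\partial\cM_d)\ge\dim_Hf(h(\Lambda))\ge s .
$$
Letting $s\nearrow2$ completes the proof. \qed

\subsection{Proof of Theorem \ref{th:julia}}

For $j\in\N$, let $\mathcal{U}_j$ be the interior in $\C$ of the set of parameters $c$ for which every $(j,j)$-controlled embedding $f$ of $J_c$ satisfies $\dim_Hf(J_c)\ge2-1/j$.

Let $V$ be any disc which meets $\partial\cM_d$. Choose $q_0\ge2$ with $2-1/j<2q_0/(q_0+j)$, and apply Proposition \ref{prop:systems} with $N\ge N_0(j,j,A,q,2-1/j)$. By \eqref{eq:inJ} and Theorem \ref{th:distortion}, the resulting disc $W\subset V$ lies in $\mathcal{U}_j$. Since $W$ is centred on $\partial\cM_d$, the set $\mathcal{U}_j\cap\partial\cM_d$ is open and dense in $\partial\cM_d$. By Baire's theorem, the intersection of these sets is a dense $G_\delta$.

Let $c$ belong to this intersection. Then $J_c$ is connected, so by Lemma \ref{lem:power} any quasisymmetric embedding $f$ of $J_c$ is $(j,j)$-controlled for all large $j$. Hence $\dim_Hf(J_c)\ge2$. \qed

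\subsection{Proof of Corollary \ref{cor:bif}}

McMullen \cite[Theorem 1.1]{McM2} proved that the bifurcation locus of a holomorphic family of rational maps over the unit disc is either empty or contains a quasiconformal image of $\partial\cM_d$ for some $d\ge2$. Quasiconformal maps are locally quasisymmetric. So a quasisymmetric embedding of a nonempty bifurcation locus induces one of a nonempty relatively open subset of $\partial\cM_d$, and Theorem \ref{th:main} applies. \qed

\section{Open questions and further comments}\label{sec:questions}

Theorem \ref{th:julia} is proved by a category argument, and it does not decide the conformal dimension of any familiar individual Julia set.

\begin{ques}
What is the conformal dimension of the Julia set of the Feigenbaum polynomial, or of the quadratic polynomial with a golden mean Siegel disc?
\end{ques}

Our argument needs the windows in which the set looks planar to occupy a proportion of scales tending to one. A single parabolic point with $q$ petals supplies the proportion $q/(q+1)$, which is why $q$ must tend to infinity. Together with \cite{Car}, Theorem \ref{th:julia} shows that both extreme values occur for connected polynomial Julia sets.

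\begin{ques}
Is there a polynomial with connected Julia set $J$ such that $1<C\dim_HJ<2$?
\end{ques}

Finally, Corollary \ref{cor:bif} has a natural counterpart for Kleinian groups. Theorem \ref{th:distortion} could be applied in that setting, given a supply of lattice systems.

\begin{ques}
Is the boundary of a Bers slice of the once-punctured torus minimal for conformal dimension?
\end{ques}

\end{document}
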